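\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\newtheorem{cit}[theorem]{Citation}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Normal subgroups of quaternionic hyperbolic lattices]{Random configurations of ball quotients,\\ and finitely generated normal subgroups of quaternionic hyperbolic lattices}
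\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all sufficiently large $n$ there are cocompact lattices in $\Sp(n,1)$ that have an infinite, finitely generated normal subgroup of infinite index. Such lattices occur in infinitely many commensurability classes for each $n$. Since they have property (T), the subgroup cannot come from a map onto an abelian group or a surface group. We instead generate a congruence subgroup by a graph of fibered complex hyperbolic lattices, placed at random, and use a small cancellation argument to show that the resulting quotient is infinite.
\end{abstract}

\maketitle

\section*{Introduction}

Call a normal subgroup of a group a \emph{fiber} if it is infinite, finitely generated, and of infinite index. We put no other condition on the quotient. The model example is the surface subgroup of a hyperbolic $3$-manifold that fibers over the circle.

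Irreducible lattices of higher rank have no fibers, by the normal subgroup theorem of Margulis \cite{Margulis}. Lattices of rank one have many infinite normal subgroups of infinite index \cite{Gromov87}, but those produced by the usual small cancellation and Dehn filling constructions are free products of infinitely many factors \cite{DGO}. Finitely generated ones are harder to find. Lattices in $\SO(2,1)$ have none. After passing to finite index, fibers exist in all lattices in $\SO(3,1)$ \cite{Agol,Wise}, and in the cocompact arithmetic lattices of simplest type in $\SO(n,1)$ for $n\ge4$ \cite{BHW,Kielak} and in $\SU(n,1)$ for $n\ge2$ \cite{LIP}. Complex hyperbolic examples go back to Livn\'e, see \cite{Kapovich98}. In these constructions the quotient is abelian or Fuchsian. For $n\ge2$, lattices in $\Sp(n,1)$ have property (T) \cite{Kostant}, which excludes such quotients.

\begin{question*}
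Can a lattice in $\Sp(n,1)$, $n\ge 2$, have a fiber? Or does the conclusion of the normal subgroup theorem hold for the finitely generated normal subgroups of these lattices?
\end{question*}

To our knowledge this had not been decided for any such lattice. We show that fibers exist.

\begin{theorem*}[Theorem~\ref{thm:main} and Corollary~\ref{cor:classes}]
There is $n_0$ such that for every $n\ge n_0$, infinitely many commensurability classes of cocompact lattices in $\Sp(n,1)$ contain a torsion-free lattice with an infinite, finitely generated normal subgroup of infinite index.
\end{theorem*}

Thus there are closed quaternionic hyperbolic manifolds having an infinite regular cover whose fundamental group is non-trivial and finitely generated. The classes we treat are those defined by totally definite quaternion algebras over $\Q(\sqrt5)$ that contain a primitive fifth root of unity. They include the class of the cocompact lattice of smallest covolume \cite{EmeryKim}. Our $n_0$ is very large, and we do not treat small $n$ or other fields.

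The closest earlier result is due to Kapovich \cite{Kapovich13}, who proved that quaternionic hyperbolic lattices are incoherent. His subgroups lie in real hyperbolic sublattices, so they are not normal. Hyperbolic groups with property (T) and a fiber can be made using versions of the Rips construction \cite{OllivierWise,BelegradekOsin}, but there the ambient group is built for the purpose.

The proof starts from a complex hyperbolic surface of Hirzebruch, whose fundamental group is a congruence group and maps onto a surface group $\Pi$ with finitely generated kernel. We glue covers of this surface along totally geodesic curves. The resulting group $\Gamma$ comes with maps
\[
G'\xleftarrow{\ f\ }\Gamma\xrightarrow{\ \rho\ }\Pi,
\]
where $G'$ is a congruence lattice in $\Sp(n,1)$, the map $f$ is onto, and $\ker\rho$ is finitely generated. Hence $f(\ker\rho)$ is a finitely generated normal subgroup. The work is to show that its index is infinite.

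For this we cut each loop into parts that stay in one complex surface and parts that follow the underlying graph. Parts of the first kind have only short accidental overlaps under $f$. Parts of the second kind have only short accidental overlaps under $\rho$, and $f$ contracts them strongly. We play these two small cancellation conditions against each other. The first is obtained by placing the surfaces at random, and this is where $n$ must be large.

Several of the techniques are classical. Separating totally geodesic submanifolds in congruence covers goes back to Millson \cite{Millson}, and gluing fibered sublattices is the method behind the incoherence results in \cite{KPV,Kapovich13}. Random labelings of graphs are from \cite{Gromov03}. The area estimate in Section~\ref{sec:rect} is a variant of Thurston's straightening argument, as used in \cite{Calegari}. The surgery on disks is Stallings' method of binding ties \cite{Stallings}.

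Sections~\ref{sec:lattices} and~\ref{sec:hirz} contain background on the two kinds of lattices. Section~\ref{sec:rect} proves a lemma about planar surfaces. In Section~\ref{sec:config} we construct a random configuration of vectors, and in Section~\ref{sec:sheets} we study the complex hyperbolic planes that it spans. The group $\Gamma$ is built in Section~\ref{sec:graph}, and the main theorem is proved in Section~\ref{sec:apps}.

\section{Background on quaternionic hyperbolic lattices}\label{sec:lattices}

Let $k=\Q(\sqrt5)\subset\R$, let $\varphi=(1+\sqrt5)/2$, and let $E=k(\zeta)$ for a primitive fifth root of unity $\zeta$. Fix a quaternion algebra $D$ over $k$ that contains $E$ and is ramified at both real places, and a maximal order $\OO\supset\OO_E$. Give the right vector space $W=D^{n+1}$ the Hermitian form
\[
h(x,y)=-\varphi\,\bar x_0y_0+\bar x_1y_1+\dots+\bar x_ny_n .
\]
It has signature $(n,1)$ at the given real place and is positive definite at the second one. In particular every subspace of $W$ is non-degenerate. The lattice $L=\OO^{n+1}$ is self-dual, and its isometry group $G$ is a cocompact lattice in $\Sp(n,1)$. Write $G(m)$ for the principal congruence subgroup of level $m$.

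Let $\HH$ be the quaternionic hyperbolic space of negative lines $[z]$. We represent points by vectors with $h(z,z)=-1$ and put $\cosh d(z,z')=|h(z,z')|$, so that the curvature is at most $-1$. For $y\in W$ and $z\in\HH$, define the \emph{size of $y$ at $z$} by
\[
\|y\|_z^2=\max\bigl\{h(y,y)+2|h(z,y)|^2,\ h(y,y)'\bigr\},
\]
where the prime denotes Galois conjugation. We will use the following facts freely. Size is invariant under isometries of $W$, and $\|y\|_{z'}\le e^{d(z,z')}\|y\|_z$. A vector has the same size at all points orthogonal to it, and this is its least size. Non-zero vectors of $L$ have size at least $1$. By cocompactness, at every point there is an $\OO$-basis of $L$ of uniformly bounded size.

\begin{cit}[{\cite[Chapters 7 and 10]{Scharlau}, \cite[Theorem 7.12]{PR}}]\label{cit:forms}
Non-degenerate Hermitian forms over $D$ are classified by their signatures at the two real places. Witt's extension theorem holds over $D$ and over $E$. If $V'$ is a Hermitian plane over $E$ that is indefinite at a real place, then $\SU(V')$ is dense in its group of finite adelic points.
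\end{cit}

\begin{cit}[\cite{HKK}]\label{cit:hkk}
A totally positive definite quadratic $\OO_k$-lattice of rank at least $5$ represents every element that it represents everywhere locally and whose two conjugates are sufficiently large.
\end{cit}

\begin{notation}\label{not:constants}
A constant is \emph{absolute} if it is independent of $D$, $n$, and all later choices. Fix an absolute integer $A\ge 2\cdot10^5C_0$, where $C_0\ge1$ comes from Lemma~\ref{lem:rect}. We assume that $n$ exceeds a suitable absolute constant. In Section~\ref{sec:config} we choose a finite amount of data depending on $D$ and $n$. After that, $T$ is a large multiple of $10$, divisible by all denominators and non-zero Gram determinants in those data. Put
\[
m=T^A,\qquad G'=G(m),\qquad R=\tfrac1{20}\log m .
\]
Constants in $O(\cdot)$ may depend on $D$ and $n$, but not on $T$ or on any random choice. All statements are for sufficiently large $T$.
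\end{notation}

Since non-zero vectors of $L$ have size at least $1$, we have:
\begin{equation}\label{eq:gap}
\text{a vector of $mT^{-6}L$ that has size $O(Tm^{1/2})$ at some point is zero.}
\end{equation}
For example, applying this to $gy-y$, for $y$ in a bounded basis, shows that every non-trivial $g\in G'$ moves every point by more than $R$. So $M=G'\backslash\HH$ is a closed manifold.

\section{Background on Hirzebruch's surface}\label{sec:hirz}

Let $V=E^3$, with basis $e_0,e_1,e_2$ and Hermitian form $h=\mathrm{diag}(-\varphi,1,1)$. Let $B$ be its complex hyperbolic plane, with the metric normalized as above. We write $o=[e_0]$ for the base point of both $B$ and $\HH$.

\begin{cit}[\cite{Hirzebruch,Ishida,YY}]\label{cit:hirz}
Let $P_1$ be the image in $\PU(2,1)$ of the principal congruence subgroup of level $1-\zeta$ in $\Un(\OO_E^3)$. The commutator subgroup of $P_1$ has index $5^5$ and acts freely on $B$. The quotient is Hirzebruch's surface, the $(\Z/5)^5$-cover of the quintic del Pezzo surface branched along its ten lines. This surface maps holomorphically onto the Fermat quintic curve $\Sigma$, with connected and reduced fibers.
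\end{cit}

Let $P\le\Un(\OO_E^3)$ be the principal congruence subgroup of level $(1-\zeta)^2$. It contains no non-trivial scalars. Put $\Pi=\pi_1\Sigma$, and give $\Sigma$ its hyperbolic metric.

\begin{lemma}\label{lem:seed}
There is an epimorphism $\rho_0\colon P\to\Pi$ with infinite, finitely generated kernel, and a $\rho_0$-equivariant holomorphic Lipschitz map $F\colon B\to\wt\Sigma$.
\end{lemma}

\begin{proof}
Sending $1+(1-\zeta)U$ to $U$ modulo $1-\zeta$ defines a homomorphism from $P_1$ to the group of self-adjoint endomorphisms of $\mathbb F_5^3$ modulo scalars. Its kernel is $P$. The six vectors
\[
e_0,\quad e_1,\quad e_2,\quad e_0+e_1,\quad e_0+e_2,\quad e_0+e_1+e_2
\]
have norms that are units, and the complex reflections of order $5$ in them map to a generating set. So $P_1/P\cong(\Z/5)^5$, and $P$ is the commutator subgroup of $P_1$.

Now take the maps induced by the fibration in Citation~\ref{cit:hirz}. Since its fibers are connected and reduced, $\rho_0$ is onto and its kernel is the image of the fundamental group of a smooth fiber \cite[Lemma 1.5]{Nori}. The kernel is infinite because $P$ is torsion-free of cohomological dimension $4$.
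\end{proof}

Fix $\alpha,\beta\in P$ whose images freely generate the fundamental group of an embedded one-holed torus in $\Sigma$. This subgroup of $\Pi$ is quasiconvex and malnormal.

\section{Thin rectangles}\label{sec:rect}

In this section $S$ is a compact connected planar surface. Its boundary is divided into $s$ \emph{sides} by finitely many \emph{corners}, at least one on each component. Let $\psi$ map $S$ to a closed manifold of curvature at most $-1$, so that each side parametrizes a geodesic segment or is constant. Lengths on sides are measured in the image.

An \emph{$\ell$-rectangle} is an embedded rectangle in $S$ that meets $\partial S$ exactly in two opposite edges, its \emph{bottom} and \emph{top}, and satisfies the following. The bottom and top each lie in a side. The bottom has length at least $\ell$. The image of each of the other two edges is homotopic relative to its endpoints to a path of length at most $2$.

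\begin{lemma}\label{lem:rect}
There is an absolute constant $C_0$ with the following property. Let $\mathcal A\subseteq\mathcal B$ be sets of sides and let $\ell\ge1$. If no $\ell$-rectangle has its bottom in $\mathcal A$ and its top in $\mathcal B$, then
\[
\sum_{\sigma\in\mathcal A}|\sigma|\le C_0\Bigl(\ell s+\sum_{\sigma\notin\mathcal B}|\sigma|\Bigr).
\]
\end{lemma}

\begin{proof}
All implied constants in this proof are absolute. After dividing each side into three, we can triangulate $S$ with the corners as vertices, using $O(s)$ triangles. Straighten $\psi$ on the edges. By Reshetnyak's majorization theorem \cite{Reshetnyak}, each triangle can be filled by a $1$-Lipschitz map from its hyperbolic comparison triangle.

To avoid degenerate triangles, replace the comparison vertices $z_1,z_2,z_3\in\R^{2,1}$ by $\sqrt2z_i+\epsilon_i\in\R^{5,1}$, where the $\epsilon_i$ are new orthonormal vectors. The new triangle is non-degenerate. Orthogonal projection maps it to the old one, and is $1$-Lipschitz. On an edge this map is monotone, depends only on the length of the edge, and loses at most $\log4$ in length. Thus $S$ gets a metric of area $O(s)$, hyperbolic in the interior and with geodesic sides, for which we may take $\psi$ to be $1$-Lipschitz. The universal cover $\wt S$ is $\mathrm{CAT}(-1)$.

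For $p$ in an open side of $\wt S$, take the largest disk in $\wt S$ tangent to the side at $p$. The open normal segments from the points $p$ to the centers of their disks are disjoint, and the normal exponential map does not decrease area. So the points of $\partial S$ whose disk has radius at least $1$ have measure $O(s)$.

The disk of any other point $p$ touches $\partial\wt S$ in finitely many points. There are at least two of these, and at most one on each closed side. Join $p$ by a \emph{chord} to the next such point $q(p)$ in counterclockwise order. Chords have length less than $2$.

Distinct chords do not cross. This is clear if they come from the same disk. Otherwise, develop the two disks into the hyperbolic plane from a common interior point of the chords. The endpoints of each chord lie outside the other open disk, so the chords lie on opposite closed sides of the radical line of the two circles. Having a common interior point, they coincide.

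Call the open sides and the corners \emph{faces}. Sort the chords into classes by the $\pi_1S$-orbit of the ordered pair of faces containing $p$ and $q(p)$. Regard the faces of $S$ as marked boundary points. Different unordered pairs give disjoint, non-homotopic arcs between marked points, so there are $O(s)$ classes.

For each class, let $I$ and $I'$ be the intervals spanned by its points $p$ and by its points $q(p)$. Then $|I|\le|I'|+4$. Since chords do not cross, the intervals $I'$ of different classes have disjoint interiors. So the classes ending at corners or on sides outside $\mathcal B$ account for a set of points $p$ of measure at most $O(s)+\sum_{\sigma\notin\mathcal B}|\sigma|$.

It remains to show that $|I|\le\ell+10$ for every class going from $\mathcal A$ to $\mathcal B$. If not, two of its chords bound a rectangle in $\wt S$ with bottom longer than $\ell+10$. Chords do not cross, so a translate of this rectangle meeting its interior would join the same two sides. A deck transformation that preserves a pair of sides is trivial. After shrinking slightly, the rectangle therefore embeds in $S$, and it is an $\ell$-rectangle.
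\end{proof}

\section{Random configurations of vectors}\label{sec:config}

\subsection{A labeled graph}

Fix a finite connected trivalent graph with its oriented edges labeled by elements of $G$, so that its fundamental group maps onto $G$. Take the cover corresponding to $G'$, and subdivide each edge into $\lceil R^2\rceil$ edges. Call the result $\Theta$. In each subdivided edge, give one new edge the old label and give the others the label $1$. The graph $\Theta$ has $e^{O(R)}$ edges. We now give the edges a second label.

\begin{lemma}\label{lem:words}
The oriented edges of $\Theta$ can be labeled by $\alpha^{\pm1},\beta^{\pm1}$ so that non-backtracking paths read reduced words, and distinct non-backtracking paths of length $\ell=\lceil R^{5/4}\rceil$ read distinct words.
\end{lemma}

\begin{proof}
Orient each subdivided edge. Choose its first two and last two letters so that the first condition holds whatever positive letters are placed between them. Choose the remaining letters independently and uniformly from $\{\alpha,\beta\}$.

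Two distinct paths reading the same word never cross the same oriented edge at the same time. A path of length $\ell$ comes near at most one trivalent vertex, so there are at least $\ell/4$ consecutive steps during which both paths read random letters. These agree with probability at most $2^{-\ell/4}$. There are only $e^{O(R)}$ pairs of paths.
\end{proof}

Put $\Phi=\pi_1\Theta$. The two labelings give a surjection $f\colon\Phi\to G'$ and a homomorphism $\theta\colon\Phi\to P$. Multiplying labels along paths from the base vertex assigns to each vertex $u$ of $\wt\Theta$ a \emph{frame} $(g_u,\gamma_u)\in G\times P$. Each coset $G'g$ occurs for $O(R^2)$ vertices of $\Theta$.

\subsection{A labeled surface}

\begin{lemma}\label{lem:moves}
Any two triples of independent negative vectors in $W$ with the same Gram matrix are connected by a sequence of moves, each of which changes one vector and preserves the Gram matrix.
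\end{lemma}

\begin{proof}
Let $W'\le W$ have dimension at least $4$, and let $a,b\in W'$ be independent, with $a^\perp\cap W'$ totally positive definite. We claim that the stabilizers of $a$ and $b$ generate $\Un(W')$.

Consider the connected Lie group $\Un(W'\otimes_\Q\R)$. If $a$ and $ga$ are independent at both places, let $b_g$ be the vector in their span with $h(a,b_g)=h(ga,b_g)=h(a,b)$. Let $\Omega$ be the open set of such $g$ for which $h(b,b)-h(b_g,b_g)$ is positive at both places. If $h(a,ga)$ is real and $g\to1$, then $b_g$ is a multiple of $a+ga$ and tends to the projection of $b$ to the line of $a$. So $\Omega$ is non-empty. The group $\Un(W')$ is dense, by the Cayley transform, and so it is generated by its elements in $\Omega$.

For such an element $g$, Citation~\ref{cit:forms} lets us add to $b_g$ a vector orthogonal to $a$ and $ga$, obtaining $b'$ with $h(b',b')=h(b,b)$. By Witt's theorem, an element fixing $a$ takes $b$ to $b'$, and an element fixing $b'$ takes $a$ to $ga$. The claim follows.

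Now fix a triple $(\xi_1,\xi_2,\xi_3)$. The elements of $\Un(W)$ taking it to a triple reachable by moves form a subgroup, which contains the pointwise stabilizer of each pair. By the claim for $W'=\xi_i^\perp$, it contains the stabilizer of each $\xi_i$. By the claim for $W'=W$, it is all of $\Un(W)$. Witt's theorem finishes the proof.
\end{proof}

Call a triple of vectors in $Pe_0$ \emph{good} if it is a basis of $V$ and its three points of $B$ have distinct images under $F$. Every orbit of the infinite normal subgroup $\ker\rho_0$ accumulates on all of $\partial B$. So we can always choose a point of $Po$ avoiding finitely many complex geodesics and finitely many fibers of $F$. In particular there is a good triple $\mathbf v$, which we fix.

We thicken $\Theta$ to a triangulated surface with boundary $\K$. Each vertex becomes a triangle, with the incident edges assigned to distinct sides. Each edge becomes a strip joining the assigned sides. Here a strip is a sequence of vertices in which every three consecutive ones span a triangle, the first and last triangles being the given ones. The strips are specified in the next proof.

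\begin{lemma}\label{lem:labels}
There are a rational number $\varepsilon>0$, a triple $\boldsymbol\xi$ in $W$, and $\Phi$-equivariant labels $v_j\in Pe_0$ and $\xi_j\in W$ on the vertices $j$ of $\wt\K$, with the following properties.
\begin{enumerate}
\item The triangle of $u\in\wt\Theta$ has labels $\gamma_u\mathbf v$ and $g_u\boldsymbol\xi$.
\item On every triangle, the $v_j$ form a good triple, and $h(\xi_i,\xi_j)=h(v_i,v_j)-\varepsilon\delta_{ij}$.
\item After translation by the inverse of the frame at one end, the labeled strips belong to a finite list. This list, $\varepsilon$, and $\boldsymbol\xi$ are independent of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many possibilities for the two labels $(g,\gamma)$ of an edge and its two assigned sides, so it suffices to construct one strip for each. Order $\mathbf v$ and $\gamma\mathbf v$ according to the assigned sides. Insert two vectors between them so that all consecutive triples are good.

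Choose $\varepsilon$ so small that subtracting $\varepsilon I$ changes the signatures of none of the resulting Gram matrices. By Citation~\ref{cit:forms}, we can choose $\boldsymbol\xi$, and we can assign $\xi$-labels backwards along each strip, starting from $g\boldsymbol\xi$. The initial triple obtained in this way has the same Gram matrix as $\boldsymbol\xi$.

Now lengthen the beginning of the strip by repeating the three vectors of $\mathbf v$ periodically. In this part, each step replaces one vector of the $\xi$-triple, and is allowed to leave it unchanged. By Lemma~\ref{lem:moves}, we can arrange that the strip starts with $\boldsymbol\xi$.
\end{proof}

The dual graph of $\K$ is a subdivision of $\Theta$. Each vertex of $\K$ lies in at most five triangles, so triangles of $\wt\K$ at dual distance at least $5$ are disjoint.

Let $\K^+$ be the disjoint union of $\K$ and one more triangle $\infty$, with frame $(1,1)$ and labels $\mathbf v,\boldsymbol\xi$. This triangle will provide a subgroup that survives in our quotient. Let $\wt\K^+$ be the union of $\wt\K$ and a free $\Phi$-orbit of copies of $\infty$, labeled equivariantly. Give each vertex $j$ the frame $(g_j,\gamma_j)$ of its triangle or of an end of its strip, equivariantly. Call two vertices \emph{close} if an edge path of length at most $20$ joins them.

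\subsection{The random vectors}

Let $\Z^n\subset L$ be the integer vectors with zeroth coordinate $0$. A \emph{pad} at $j$ is a pair $a,b\in g_j\Z^n$ with $h(a,b)=1$.

Orient the edges of $\K^+$. At each vertex $j$ we choose a pad $(a_j,b_j)$, a pad $(a_e,b_e)$ for each outgoing edge $e$, and two \emph{norm pads}. We require that every pad at $j$ be orthogonal to all other pads, and to all $\xi_i$, at vertices within distance $30$ of $j$.

This is possible for $n$ larger than an absolute constant. Indeed, each pad must lie in a primitive sublattice of $g_j\Z^n$ of absolutely bounded corank $r$. The discriminant group of this sublattice is generated by $r$ elements. If $n>2r$, its Gram matrix therefore has an elementary divisor $1$, which gives a pad.

We can also make the choices equivariant, with the $g_j^{-1}$-translates of the pads in a finite set independent of $T$. To do so, color the vertices of $\K^+$ with boundedly many colors, distinct within distance $30$, and choose pads one color at a time. At each stage only finitely many sets of conditions occur after translation by $g_j^{-1}$. This completes the finite data of Notation~\ref{not:constants}.

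Choose $y_j$ uniformly among the vectors of $L$ that have size at most $T^{2/5}$ at $g_jo$ and are orthogonal to all pads and all $\xi_i$ within distance $30$ of $j$. Do this equivariantly, and independently for different vertices of $\K^+$. Since $\OO$ has rank $8$ over $\Z$, there is an absolute constant $c_0$ such that each value of $y_j$ has probability
\begin{equation}\label{eq:prob}
O\bigl(T^{-\frac{16}{5}(n-c_0)}\bigr).
\end{equation}
Define
\[
x_j=T\xi_j+y_j+b_j+\sum_{e\colon j\to i}b_e-\sum_{e\colon i\to j}a_e\,h(y_i,y_j)+w_j\ \in L,
\]
where $w_j$ is chosen equivariantly in the $\OO$-span of the norm pads at $j$ so that $h(x_j,x_j)=-\varphi T^2$.

To see that $w_j$ exists, note that its norm must be a prescribed element of $\OO_k$, equal to $\varepsilon T^2+O(T^{8/5})$ at both places. Fix $\eta\in\OO_E$ with $\eta+\bar\eta=1$, which is possible since $\zeta+\bar\zeta$ is a unit. For a pad $(a,b)$, at each prime one of $a$, $b\eta$, $a+b\eta$ has unit norm. The reduced norm maps each completion of $\OO$ onto the completion of $\OO_k$. So the span of the norm pads represents all integers at every finite place, and Citation~\ref{cit:hkk} applies.

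The following properties are immediate from the construction.

\begin{lemma}\label{lem:x}
If $i,j$ lie in a common triangle then $h(x_i,x_j)=T^2h(v_i,v_j)$. If $i,j$ are close then $h(a_i,x_j)=\delta_{ij}$. The vector $x_j$ has size $O(T)$ at $g_jo$, so $d([x_j],g_jo)=O(1)$. It determines $y_j$, and it depends only on the $y_i$ with $i$ equal or adjacent to $j$. \qed
\end{lemma}

\section{Overlaps of complex hyperbolic planes}\label{sec:sheets}

For an edge or triangle $\sigma$ of $\wt\K^+$, let $V_\sigma$ and $W_\sigma$ be the spans of its vectors $x_j$ over $E$ and over $D$. The negative vectors of $V_\sigma$ define a totally geodesic complex hyperbolic line or plane $B_\sigma\subset\HH$. It is acted on cocompactly by the arithmetic group
\[
P_\sigma=\{g\in G'\mid gV_\sigma=V_\sigma\text{ and $g$ is the identity on }W_\sigma^\perp\}.
\]
For a triangle $\tau$, let $\iota_\tau\colon V\to V_\tau$ be the isometry $v_j\mapsto x_j/T$.

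Suppose that $x_1,\dots,x_r$ belong to mutually close vertices. Their orthogonal complement is spanned by vectors of $L$ of size $O(T)$, namely the vectors $y-\sum a_ih(x_i,y)$ for $y$ in a bounded basis. If $g\in G'$ is the identity on this complement, then
\begin{equation}\label{eq:matrix}
g=1+m\sum_{i,j}x_iU_{ij}\,h(x_j,\cdot)\qquad\text{with }U_{ij}\in\OO,
\end{equation}
since $mU_{ij}=h(a_i,(g-1)a_j)$. Thus $P_\sigma$ consists of the isometries \eqref{eq:matrix} with $i,j\in\sigma$ and $U_{ij}\in\OO_E$. For these,
\begin{equation}\label{eq:theta}
\theta(g)=1+mT^2\sum_{i,j}v_iU_{ij}\,h(v_j,\cdot)
\end{equation}
lies in $P$, and equals $\iota_\tau^{-1}g\iota_\tau$ for every triangle $\tau\supseteq\sigma$. In particular $\theta$ identifies $P_\tau$ with a finite index subgroup of $P$.

\subsection{Close triangles}

The results of this subsection hold for every choice of the $y_j$. Let $\pr_\sigma$ be the orthogonal projection onto $W_\sigma$. Let $J_\sigma$ be the isometry of $W$ that fixes $W_\sigma^\perp$ and sends $x_j$ to $x_j\zeta$ for $j\in\sigma$. It fixes $B_\sigma$ pointwise, and $V_\sigma=\{y\mid J_\sigma y=y\zeta\}$. The maps $\pr_\sigma$, $J_\sigma$, and $J_\sigma\pr_\sigma$ take $L$ into $T^{-3}L$, and do not increase sizes at points of $B_\sigma$.

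\begin{lemma}\label{lem:self}
If $g\in G'$ and $d(B_\sigma,gB_\sigma)\le5R$, then $g\in P_\sigma$.
\end{lemma}

\begin{proof}
Take $z\in B_\sigma$ within $5R+1$ of $gB_\sigma$. For $y$ in a bounded basis at $z$, the vector $(gJ_\sigma g^{-1}-J_\sigma)y$ lies in $mT^{-3}L$ and has size $O(e^{10R})$. By \eqref{eq:gap}, $g$ commutes with $J_\sigma$. So it preserves $V_\sigma$ and $W_\sigma^\perp$. Applying \eqref{eq:gap} to $gy-y$, for $y\in L\cap W_\sigma^\perp$ of size $O(T)$, shows that it is the identity on $W_\sigma^\perp$.
\end{proof}

\begin{lemma}\label{lem:transitive}
Let $\tau=\{1,2,3\}$ be a triangle and let $u\in V_\tau$ satisfy $h(x_i,u)=\delta_{i1}$. If $u'=u+m\sum x_it_i$ with $t_i\in\OO_E$, and $h(u',u')=h(u,u)$, then $u'\in P_\tau u$.
\end{lemma}

\begin{proof}
Let $Q$ be the Gram matrix of $x_1,x_2,x_3$. In this basis, $P_\tau$ consists of the matrices $1+mUQ$ with $U$ integral and $U+U^*+mU^*QU=0$. We need such a $U$ with first column $t$. The hypothesis on norms is the $(1,1)$-entry of this equation.

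We first work over $\OO_E\otimes\Z_\ell$ for a prime $\ell$. Suppose $\ell\mid T$, and write $U'=mU^*QU$. The equations
\[
U_{1j}=-\bar t_j-U'_{1j},\quad U_{jj}=-\eta U'_{jj}\quad(j=2,3),\qquad U_{23}=-U'_{23},\quad U_{32}=0
\]
have a solution by the contraction principle, and this is the required $U$. Suppose $\ell\nmid T$. Then $\ell$ is unramified in $E$, the matrix $Q$ is unimodular, and $u,u'$ are integral vectors of the same unit norm. Their orthogonal complements are unimodular of rank $2$, hence isometric, so again there is a solution.

In both cases we can make the determinant $1$ by composing with a complex reflection in $x_2$, which fixes $u$. This reflection has the required form, because the determinant is congruent to $1$ modulo $mT^2$, and $h(x_2,x_2)=-\varphi T^2$.

By Witt's theorem some element of $\SU(V_\tau)$ takes $u$ to $u'$. It differs from the local solutions by a finite adelic point of the stabilizer $\SU(x_2E+x_3E)$ of $u$. Strong approximation (Citation~\ref{cit:forms}) now gives a global solution.
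\end{proof}

\begin{lemma}\label{lem:adjacent}
Let $\tau=\{1,2,3\}$ and $\tau'=\{2,3,4\}$ share the edge $e$.
\begin{enumerate}
\item If $g\in G'$ and $d(B_\tau,gB_{\tau'})\le2$, then $g\in P_\tau P_{\tau'}$.
\item A point of $B_\tau$ within distance $2$ of $B_{\tau'}$ is within distance $O(1)$ of $B_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), measure sizes at a point of $B_\tau$ within distance $3$ of $gB_{\tau'}$. If $y\in L$ is orthogonal to $x_1,\dots,x_4$ and has size $O(T)$, then $gy$ also has size $O(T)$. So $gy=y$ by \eqref{eq:gap}, and $g$ has the form \eqref{eq:matrix} with $i,j\le4$.

Put $\nu=x_1-\pr_{\tau'}x_1\in T^{-3}L$. Then $h(x_i,\nu)=\delta_{i1}h(\nu,\nu)$, so $\pr_\tau\nu=u\,h(\nu,\nu)$, with $u$ as in Lemma~\ref{lem:transitive}. The vectors $g\nu$ and $(1-\pr_\tau)\nu$ have size $O(T)$, since they are orthogonal to $gW_{\tau'}$ and $W_\tau$ respectively. Both
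\[
(1-\pr_\tau)(g\nu-\nu)\qquad\text{and}\qquad J_\tau\pr_\tau(g\nu)-\pr_\tau(g\nu)\zeta
\]
lie in $mT^{-6}L$, so they vanish by \eqref{eq:gap}. Therefore
\[
g\nu-\nu=m\sum_ix_iU_{i1}\,h(\nu,\nu)\in V_\tau .
\]
This means that $U_{41}=0$ and $U_{i1}\in\OO_E$. Also $\pr_\tau(g\nu)$ and $\pr_\tau\nu$ have the same norm. Lemma~\ref{lem:transitive} gives $p\in P_\tau$ with $p\nu=g\nu$. Replacing $g$ by $p^{-1}g$, we may assume that $g$ is the identity on $W_{\tau'}^\perp$.

Apply the same argument to $g^{-1}$, with the triangles exchanged. After multiplying $g$ on the right by an element of $P_{\tau'}$, it is the identity on $W_\tau^\perp+W_{\tau'}^\perp=W_e^\perp$. It then commutes with the $1$-Lipschitz projection of $\HH$ induced by $\pr_e$. This projection maps both $B_\tau$ and $B_{\tau'}$ to $B_e$. Hence $d(B_e,gB_e)\le2$, and $g\in P_e$ by Lemma~\ref{lem:self}.

For (2), write the point as $z=\sum_{i\le3}x_ic_i/T$. The vector $w_1$ is orthogonal to $W_{\tau'}$, so it has size $O(T)$ at $z$. Since $h(w_1,z)=h(w_1,w_1)c_1/T$ and $h(w_1,w_1)\sim\varepsilon T^2$, we get $c_1=O(1)$. So the component of $z$ orthogonal to $W_e$ is bounded.
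\end{proof}

\begin{lemma}\label{lem:window}
Let $\sigma_0,\dots,\sigma_{10}$ be a geodesic in the dual tree of $\wt\K$, and let $k_0,\dots,k_{10}\in G'$. If some $z\in\HH$ is within distance $R$ of every $k_iB_{\sigma_i}$, then there is $g\in G'$ with $k_i\in gP_{\sigma_i}$ for all $i$.
\end{lemma}

\begin{proof}
All vertices of these triangles are close, and $\sigma_0$ is disjoint from $\sigma_{10}$. For $y\in W$, put $y''=\sum_{j\in\sigma_0}a_jh(x_j,y)$ and $y'=y-y''$. Then $y'\perp W_{\sigma_0}$ and $y''\perp W_{\sigma_{10}}$. Define
\[
gy=k_0y'+k_{10}y''.
\]
This linear map takes $L$ into $L$ and is congruent to $1$ modulo $m$.

Fix $j\in\sigma_0$ and a bounded basis of $L$ at $g_jo$. The images of its vectors under $g$ have size $O(Te^R)$ at $z$. So for basis vectors $y_1,y_2$, the element $h(gy_1,gy_2)-h(y_1,y_2)$ of $m\OO$ is $O(T^2e^{2R})$ at both places, and is zero. Since $L$ is self-dual, $g\in G'$.

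The same bound on sizes gives $d(g^{-1}z,g_jo)\le R+\log T+O(1)\le2R$. Every $B_{\sigma_i}$ passes within $O(1)$ of $g_jo$. Lemma~\ref{lem:self} now applies to $g^{-1}k_i$.
\end{proof}

\subsection{Remote triangles}

There is a positive integer $c$, independent of $T$, such that $cT\iota_\tau(\OO_E^3)\subseteq L$ for all $\tau$. We may assume that $c^2\mid T$. Let $\mathcal E$ be the set of all $E$-linear isometric embeddings $\kappa\colon V\to W$ with $cT\kappa(\OO_E^3)\subseteq L$. The group $G$ acts on $\mathcal E$ on the left, and $P$ acts on the right. Write $W_\kappa$ for the $D$-span of $\kappa V$.

\begin{lemma}\label{lem:dioph}
Let $\kappa,\kappa'\in\mathcal E$. If two points of $\kappa B$ at distance at least $17\log T$ are both within distance $2$ of $\kappa'B$, then $\dim_D(W_\kappa\cap W_{\kappa'})\ge2$.
\end{lemma}

\begin{proof}
Let $2t$ be the distance between the points. By convexity their midpoint is within distance $2$ of $\kappa'B$. Composing with elements of $P$, we may assume that it is within $O(1)$ of both $\kappa o$ and $\kappa'o$.

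Let $q$ be the Gram matrix of the projections of $\kappa e_0,\kappa e_1,\kappa e_2$ to $W_{\kappa'}^\perp$. It is positive semidefinite. Its entries lie in $(cT)^{-4}\OO$ and are $O(1)$ at both places. If the conclusion fails, then $q$ has rank at least $2$, so it has a non-zero principal minor $q_{ii}q_{jj}-|q_{ij}|^2$. This minor lies in $(cT)^{-8}\OO_k$ and has bounded conjugate, so it is at least a constant times $T^{-16}$.

Write the two points as the images of $z\cosh t\pm z'\sinh t$, where $z'$ is a unit vector orthogonal to $z$. The form $q$ is at most $\sinh^22$ on both vectors. So it is $O(e^{-2t})$ on $z$ and on $z'$. As $z$ is within $O(1)$ of $o$, it follows that $q$ has two eigenvalues that are $O(e^{-2t})$. Hence all its principal $2\times2$ minors are $O(e^{-2t})$. This gives $2t\le16\log T+O(1)$, a contradiction.
\end{proof}

Call two triangles of $\K^+$ \emph{remote} if they have no lifts all of whose vertices are mutually close.

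\begin{proposition}[Remote planes are in general position]\label{prop:random}
If $n$ exceeds an absolute constant, then the $y_j$ can be chosen so that the following holds. Whenever $\tau,\tau'$ are lifts of remote triangles, and $g\in G'$ satisfies $d(B_\tau,gB_{\tau'})\le2$, we have $\dim_D(W_\tau\cap gW_{\tau'})\le1$.
\end{proposition}

\begin{proof}
Say that a remote pair \emph{conflicts} if the conclusion fails for it. Fix a lift of each triangle $\tau$ of $\K^+$, and let $(g_\tau,\gamma_\tau)$ be the frame of one of its vertices. Then $\kappa_\tau=\iota_\tau\gamma_\tau\in\mathcal E$ takes $o$ to within $O(1)$ of $g_\tau o$.

Fix $\tau$, and condition on the variables on which $\kappa_\tau$ depends. If $\tau'$ is remote from $\tau$, then by \eqref{eq:prob} and Lemma~\ref{lem:x} each value of $\kappa_{\tau'}$ has probability $O(T^{-\frac{48}5(n-c_0)})$. We count the values that give a conflict.

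Let $P_*\le P$ be the principal congruence subgroup of level $mT^3$, and let $\Omega$ be a set of coset representatives. Then $|\Omega|\le(mT^3)^{36}$. For $\gamma\in P_*$ and $\kappa\in\mathcal E$, the isometry $1+\kappa(\gamma-1)\kappa^*$ lies in $G'$ and takes $\kappa$ to $\kappa\gamma$. Here maps are extended $D$-linearly, and $\kappa^*$ is the adjoint. Since $P$ is cocompact, a conflict therefore gives $g\in G'$ and $\omega,\omega'\in\Omega$ such that $\kappa=g\kappa_{\tau'}\omega'$ satisfies
\[
d(\kappa o,\kappa_\tau\omega o)=O(1)\qquad\text{and}\qquad\dim_D(W_\kappa+W_\tau)\le4 .
\]
The three vectors $cT\kappa e_i\in L$ have size $O(T)$ at $\kappa_\tau\omega o$. One of them spans $W_\kappa+W_\tau$ together with $W_\tau$. By a packing argument there are $O(T^{8(n+1)})$ choices for that one, and then $O(T^{32})$ for each of the others. So a conflict forces the orbit $G'\kappa_{\tau'}$ into a set of $O(|\Omega|^2T^{8n+72})$ orbits. This set does not depend on $\tau'$.

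A given orbit $G'\kappa$ arises from only $O(R^2)$ pairs consisting of a triangle $\tau'$ and a value of $\kappa_{\tau'}$. Indeed, if $\kappa_{\tau'}=g\kappa$ with $g\in G'$, then $g_{\tau'}^{-1}g$ moves $\kappa o$ to within $O(1)$ of $o$. There are $O(1)$ such elements of $G$. Each determines the coset $G'g_{\tau'}$, which occurs for $O(R^2)$ triangles, and then determines the value.

Consequently
\[
\sum_{\tau'}\mathbb P(\tau,\tau'\text{ conflict})=O\bigl(R^2\,T^{72A+288+8n-\frac{48}5(n-c_0)}\bigr).
\]
For $n$ above an absolute constant, this tends to $0$ as $T\to\infty$, uniformly in $\tau$. Each event depends on boundedly many variables, and each variable affects boundedly many triangles. So the probabilities of all events sharing a variable with a given one sum to less than $1/4$. By the Lov\'asz local lemma \cite[Lemma 5.1.1]{AlonSpencer}, applied with weights equal to twice the probabilities, there is an outcome with no conflicts.
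\end{proof}

We fix such a choice from now on.

\section{A graph of ball quotients}\label{sec:graph}

The groups $P_\tau$ and $P_e$, for triangles $\tau$ and interior edges $e$ of $\wt\K$, form a tree of groups on which $\Phi$ acts. The triangle $\infty$ is not used here. Let $\Gamma$ be the semidirect product of the fundamental group of this tree of groups with $\Phi$. Equivalently, $\Gamma$ is the fundamental group of a finite graph of groups over the dual graph of $\K$.

The inclusions $P_\tau\le G'$ extend $f$ to an epimorphism $f\colon\Gamma\to G'$. Formula \eqref{eq:theta} extends $\theta$ to $\Gamma\to P$. Put
\[
\rho=\rho_0\theta\colon\Gamma\to\Pi\qquad\text{and}\qquad N=f(\ker\rho).
\]

\begin{proposition}\label{prop:fg}
The group $N$ is an infinite, finitely generated normal subgroup of $G'$.
\end{proposition}

\begin{proof}
It is normal because $f$ is onto. For an edge $e=\{i,j\}$, the map $F$ is non-constant on the complex geodesic through $[v_i]$ and $[v_j]$, since our triples are good. It induces a non-constant holomorphic map from a compact Riemann surface to $\rho(P_e)\backslash\wt\Sigma$. So the latter is compact, and $\rho(P_e)$ has finite index in $\Pi$.

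It follows that $\ker\rho$ has finitely many orbits of edges on the Bass--Serre tree of $\Gamma$. Its vertex stabilizers are isomorphic to finite index subgroups of $\ker\rho_0$, so they are finitely generated. Hence $\ker\rho$ is finitely generated. These stabilizers are infinite, and $f$ is injective on them.
\end{proof}

Let $\wt Y$ be the tree of spaces with one copy of $B_\tau$ for each coset $\gamma P_\tau$, where $\tau$ runs through $\Phi$-orbit representatives, glued along the copies of the $B_e$. Call these copies of the $B_\tau$ \emph{sheets}, and denote them by $\gamma\tau$. The gluings are along convex subsets, so $\wt Y$ is $\mathrm{CAT}(-1)$. There are equivariant maps
\[
f\colon\wt Y\to\HH\qquad\text{and}\qquad\rho\colon\wt Y\to\wt\Sigma ,
\]
given on $B_\tau$ by the inclusion and by $F\iota_\tau^{-1}$. The first is isometric on each sheet, and the second is $O(1)$-Lipschitz.

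A \emph{chain} is a geodesic sequence of sheets in the Bass--Serre tree. It is \emph{standard} if it has the form $(\gamma\sigma_i)$, for some $\gamma\in\Gamma$ and a geodesic $(\sigma_i)$ in the dual tree of $\wt\K$. If it has at least six sheets, then $\gamma$ is determined by the chain and the $\sigma_i$. This is because $W_{\sigma_0}^\perp+W_{\sigma_5}^\perp=W$, so that $P_{\sigma_0}\cap P_{\sigma_5}=1$.

\begin{lemma}\label{lem:standard}
A chain of eleven sheets that all meet one ball of radius $R$ is standard.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:self}, distinct $P_\tau$-translates of $B_e$ are more than $5R$ apart. So the chain projects to a non-backtracking path in the dual graph of $\K$. Lift this path to $(\sigma_i)$, and write the chain as $(\delta_i\sigma_i)$. By Lemma~\ref{lem:window}, there is $g\in G'$ with $f(\delta_i)\in gP_{\sigma_i}$ for all $i$. Choose $\gamma\in\delta_0P_{\sigma_0}$ with $f(\gamma)=g$.

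Suppose the $i$th sheet is $\gamma\sigma_i$. Then the next is $\gamma p\sigma_{i+1}$ for some $p\in P_{\sigma_i}$. Applying $f$ shows that $p\in P_{\sigma_i}\cap P_{\sigma_{i+1}}$, which is the group of the common edge. So the next sheet is $\gamma\sigma_{i+1}$.
\end{proof}

The ends of a standard chain of eleven sheets have disjoint images in $\HH$. So each point of $\wt Y$ has a neighborhood meeting only finitely many sheets. The stabilizer of a point therefore preserves a sheet, and so is trivial. Thus $Y=\Gamma\backslash\wt Y$ is a compact locally $\mathrm{CAT}(-1)$ space with fundamental group $\Gamma$, and we have maps $f\colon Y\to M$ and $\rho\colon Y\to\Sigma$.

The next two lemmas are our small cancellation conditions.

\begin{lemma}\label{lem:foverlap}
Let $p_1,p_2$ lie in one sheet, with $d(p_1,p_2)\ge17\log T$.
\begin{enumerate}
\item No $G'$-translate of $B_\infty$ is within distance $2$ of both $f(p_1)$ and $f(p_2)$.
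\item If $q_1,q_2$ lie in one sheet and $d(f(p_i),f(q_i))\le2$ for $i=1,2$, then there is $\gamma\in\ker f$ with $d(p_i,\gamma q_i)=O(1)$ for $i=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the $p_i$ lie in the sheet $\tau$. Suppose their images are within distance $2$ of $gB_{\tau'}$, with $g\in G'$. By Lemma~\ref{lem:dioph} and Proposition~\ref{prop:random}, the triangles are not remote. This proves (1).

For (2), choose the lift $\tau'$ with its vertices close to those of $\tau$, and let the $q_i$ lie in $\delta\tau'$, with $g=f(\delta)$. The vectors $x_i$ for $i\in\tau$ and $gx_j$ for $j\in\tau'\setminus\tau$ are independent, since pairing them with the corresponding $a_i$ gives the identity matrix modulo $m$. By Lemma~\ref{lem:dioph} there are at most four of them. So $\tau'$ equals $\tau$ or shares an edge with it. By Lemmas~\ref{lem:self} and~\ref{lem:adjacent}(1), $g=pp'$ with $p\in P_\tau$ and $p'\in P_{\tau'}$. Then $\gamma=pp'\delta^{-1}$ lies in $\ker f$ and moves the $q_i$ into the sheet $p\tau'$. This sheet is equal or adjacent to $\tau$, and Lemma~\ref{lem:adjacent}(2) gives the bound.
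\end{proof}

For each vertex $u$ of $\wt\Theta$, equivariantly choose a vertex $j$ of its triangle $\tau$, and let $z_u$ be the point $[x_j]$ of the sheet $\tau$. Let $Z\subset\wt Y$ be the set of all $z_u$.

\begin{lemma}\label{lem:rhooverlap}
The map $u\mapsto\rho(z_u)$ is a quasi-isometric embedding with constants $O(1)$, and
\[
d(f(z_u),f(z_{u'}))=O\bigl(1+d(u,u')/R^2\bigr).
\]
Suppose that $p_1,p_2$ are within $O(1)$ of a translate of $Z$, and that the same holds for $q_1,q_2$. If $d(\rho(p_i),\rho(q_i))=O(1)$ and $d(\rho(p_1),\rho(p_2))\ge\frac12R^{3/2}$, then there is $\gamma\in\ker\rho$ with $d(p_i,\gamma q_i)=O(1)$ for $i=1,2$.
\end{lemma}

\begin{proof}
The point $\rho(z_u)$ is within $O(1)$ of $\rho_0(\gamma_u)F(o)$. By Lemma~\ref{lem:words}, $u\mapsto\gamma_u$ embeds $\wt\Theta$ as a subtree of the Cayley tree of $\langle\alpha,\beta\rangle$. This gives the first claim. The second holds because $f(z_u)$ is within $O(1)$ of $g_uo$, and each subdivided edge carries at most one non-trivial $G$-label.

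For the last claim, we may take the translates to be $Z$ and $\delta Z$. Bounded neighborhoods of distinct cosets of a malnormal quasiconvex subgroup have bounded intersection, so $\rho(\delta)\in\rho_0\langle\alpha,\beta\rangle$. Our subtree and its translate by $\rho(\delta)$ then share a path of length greater than $\lceil R^{5/4}\rceil$. By Lemma~\ref{lem:words}, $\rho(\delta)=\rho(\phi)$ for some $\phi\in\Phi$. Put $\gamma=\phi\delta^{-1}$. Then $p_i$ and $\gamma q_i$ are both near $Z$ and have nearby images under $\rho$. By the first claim they are within $O(1)$ of each other.
\end{proof}

A \emph{segment} in $Y$ is a geodesic that lifts to a single sheet. A \emph{run} is a geodesic with a lift that follows, within distance $O(1)$ and in order, the points $z_u$ along a geodesic of $\wt\Theta$. The \emph{$f$-length} or \emph{$\rho$-length} of a path is the distance between the images of the endpoints of a lift.

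\begin{lemma}\label{lem:decompose}
Every closed geodesic in $Y$ can be divided into segments and runs so that the following holds. If $s$ is the number of parts, $\lambda$ is the total length of the segments, and $\mu$ is the total $\rho$-length of the runs, then
\[
s\le242\,\lambda/R+O(\mu/R^2).
\]
\end{lemma}

\begin{proof}
If the corresponding element of $\Gamma$ preserves a sheet, then the geodesic is a single segment of length at least $R$. Otherwise a lift crosses, in order, the sheets along an axis in the Bass--Serre tree. Divide it periodically into pieces, one in each of these sheets, allowing pieces of length zero.

Call a piece \emph{inner} if it and the five pieces on either side all have length at most $R/11$. The other pieces will be our segments. Each of them is within five steps of a segment longer than $R/11$, so there are at most $121\lambda/R$ of them in a period.

By Lemma~\ref{lem:standard}, the eleven sheets around an inner piece form a standard chain. By the uniqueness of the translating element, the sheets around a whole string of consecutive inner pieces form one standard chain. Translate it so that it is $(\sigma_i)$.

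An endpoint $z$ of an inner piece lies in some $B_e$. It minimizes $d(z_-,z)+d(z,z_+)$ on $B_e$, where $z_\pm\in B_{e_\pm}$ are the neighboring division points. In their common sheet, $B_{e_\pm}$ and $B_e$ are distinct complex geodesics through a point $[x_j]$ with $j\in e$. Only finitely many such configurations occur up to isometry. So the projections of $z_\pm$ to $B_e$ are within $O(1)$ of these points $[x_j]$. By hyperbolicity, so is the minimizer $z$.

Hence every maximal string of inner pieces is a run. If some piece is not inner, then there are at most as many runs as segments. If all pieces are inner, then the geodesic is a single run and represents a conjugate of a non-trivial element of $\Phi$. The girth of $\Theta$ is at least $R^2$, so in this case $1=O(\mu/R^2)$ by Lemma~\ref{lem:rhooverlap}.
\end{proof}

\section{Finitely generated normal subgroups}\label{sec:apps}

\begin{proposition}[The quotient is infinite]\label{prop:inject}
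We have $N\cap P_\infty=1$.
\end{proposition}

\begin{proof}
Suppose that $1\ne g\in N\cap P_\infty$. Let $\mathcal M$ be the double mapping cylinder
\[
M\cup_f\bigl(Y\times[-1,1]\bigr)\cup_\rho\Sigma .
\]
The closed geodesic of $g$ in $M$ lifts to $B_\infty$. It is null-homotopic in $\mathcal M$, since $g\in f(\ker\rho)$.

Consider maps of a disk to $\mathcal M$ with this boundary that are transverse to $Y\times\{0\}$. The preimage of $Y\times\{0\}$ is a finite union of circles. If a circle is null-homotopic in $Y$, we can remove it and all circles inside it by redefining the map on the disk that it bounds. So we may assume that every circle maps to a closed geodesic in $Y$. Choose such a map for which the total length of the circles is within $1$ of the infimum. There is at least one circle, since $g\ne1$.

Divide the circles as in Lemma~\ref{lem:decompose}, and let $s,\lambda,\mu$ be the totals over all circles. Then
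\begin{equation}\label{eq:s}
1\le s\le242\,\lambda/R+O(\mu/R^2).
\end{equation}
The circles cut the disk into planar regions. After retracting the mapping cylinders, each region maps to $M$ or to $\Sigma$, and each circle borders one region of each kind. The segments and runs are the sides of these regions. The boundary of the disk is one more side. In each region, straighten the sides relative to the corners, so that Lemma~\ref{lem:rect} applies. The $\rho$-image of a run is a uniform quasigeodesic, so its straightening can be parametrized to stay within $O(1)$ of it.

We will use the following surgery. Suppose that a rectangle in a region has its bottom and top on circles. Lift its image to $\HH$ or $\wt\Sigma$. Suppose that the bottom and top have lifts to $\wt Y$, compatible with this lift, whose corresponding endpoints are within $O(1)$ of each other. Join these endpoints by geodesics. The images of the other two edges of the rectangle are homotopic to the images of these geodesics, and the resulting loop is null-homotopic in $Y$. We can therefore redefine the map near the rectangle so that the rectangle passes to the other side of $Y\times\{0\}$. In the system of circles, this replaces the bottom and top by two paths of length $O(1)$. By our choice of the disk, the bottom has length $O(1)$ in $Y$.

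First consider the regions mapping to $\Sigma$. By Lemma~\ref{lem:rhooverlap} and the surgery, no $R^{3/2}$-rectangle has both its bottom and top in runs. The segments have total $\rho$-length $O(\lambda)$. Summing Lemma~\ref{lem:rect} over these regions and using \eqref{eq:s}, we get
\[
\mu=O(R^{3/2}s+\lambda)=O(R^{1/2}\lambda)+O(R^{-1/2}\mu).
\]
So $\mu=O(R^{1/2}\lambda)$. Substituting in \eqref{eq:s} gives
\[
1\le s\le243\,\lambda/R,
\]
and in particular $\lambda>0$. By Lemma~\ref{lem:rhooverlap}, the runs have total $f$-length $O(s+\mu/R^2)=O(\lambda/R)$.

Now consider the regions mapping to $M$. Let $\mathcal A$ be the set of segments, and let $\mathcal B$ consist of $\mathcal A$ and the boundary of the disk. By Lemma~\ref{lem:foverlap} and the surgery, no $(17\log T)$-rectangle has its bottom in $\mathcal A$ and its top in $\mathcal B$. These regions have $s+1\le2s$ sides in total. Since $\log T=20R/A$, Lemma~\ref{lem:rect} gives
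\[
\lambda\le C_0\Bigl(17\log T\cdot\frac{486\,\lambda}{R}+O(\lambda/R)\Bigr)
=\Bigl(\frac{165240\,C_0}{A}+O(1/R)\Bigr)\lambda .
\]
As $A\ge2\cdot10^5C_0$ and $\lambda>0$, this is impossible for large $T$.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$, let $D$ be a totally definite quaternion algebra over $\Q(\sqrt5)$ containing a primitive fifth root of unity, and let $G<\Sp(n,1)$ be the associated cocompact lattice. Then some torsion-free principal congruence subgroup $G(m)$ has an infinite, finitely generated normal subgroup $N$ of infinite index. Moreover, a cocompact lattice of $\PU(2,1)$ embeds in $G(m)/N$.
\end{theorem}

\begin{proof}
All lower bounds imposed on $n$ were absolute. By Proposition~\ref{prop:fg}, the subgroup $N$ is infinite, finitely generated, and normal in $G'=G(m)$. By Proposition~\ref{prop:inject}, the group $P_\infty$ embeds in the quotient. It is isomorphic to a finite index subgroup of $P$.
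\end{proof}

\begin{corollary}\label{cor:classes}
For each $n\ge n_0$, there are infinitely many commensurability classes of cocompact lattices in $\Sp(n,1)$ in which every lattice has a finite index subgroup with a fiber.
\end{corollary}

\begin{proof}
A fiber of $G(m)$ meets every finite index subgroup in a fiber of that subgroup. So the conclusion holds for the commensurability class of $G$. Infinitely many primes of $k$ are inert in $E$. Any even number of them, together with the two real places, is the ramification set of a quaternion algebra containing $E$. The commensurability class of $G$ determines $D$ up to an automorphism of $k$, see \cite{EmeryKim}, so we obtain infinitely many classes.
\end{proof}

\end{document}
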